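\documentclass[12pt,a4paper,leqno]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,esint,enumerate}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\bbS}{\mathbb{S}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calI}{\mathcal{I}}
\newcommand{\calJ}{\mathcal{J}}
\newcommand{\calR}{\mathcal{R}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\calT}{\mathcal{T}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\ave}[1]{\langle #1\rangle}
\newcommand{\vare}{\varepsilon}
\newcommand{\BMO}{\operatorname{BMO}}
\newcommand{\Var}{\operatorname{Var}}

\numberwithin{equation}{section}
\swapnumbers
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}

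\title[The exact range for entangled singular integrals]{The exact range for entangled singular integrals on hypergraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the Lebesgue exponents for which the $T1$ conditions imply the boundedness of an entangled singular
integral on a complete $r$-partite hypergraph: no vertex may lie on all the edges that carry a finite exponent. In particular,
the model form with cubical structure is bounded for all H\"older exponents in $(1,\infty)$, in every dimension.
We reduce the form to dyadic shifts and paraproducts, and prove sparse bounds for these with an entropy functional.
\end{abstract}

\maketitle

\section{Introduction}
In this paper we find the exact range of exponents for \emph{entangled} singular integrals, in which every integration variable is
shared by several functions. The model example is the form with cubical structure
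\begin{equation}\label{eq:cube}
\operatorname{p.v.}\int_{\R^r}\int_{\R^r} k(x^0-x^1)\prod_{\omega\in\{0,1\}^r}F_\omega(x_1^{\omega_1},\dots,x_r^{\omega_r})\,dx^0\,dx^1,
\end{equation}
where $k$ is a Calder\'on--Zygmund kernel. Durcik \cite{Du1, Du2} bounded it for $r=2$. Durcik and Thiele \cite{DT} treated all $r$ with the
exponents $p_\omega=2^r$, and Durcik, Slav\'ikov\'a and Thiele \cite{DST} reached the range $2^{r-1}<p_\omega\le\infty$. We remove the threshold
$2^{r-1}$ and decide which exponents may be infinite.

The subject goes back to the work of Kova\v c \cite{Ko} on the twisted paraproduct. Kova\v c and Thiele \cite{KT} proved a $T1$ theorem for
entangled forms on bipartite graphs and raised the question of the optimal range. Stip\v ci\'c \cite{Sti} extended their theorem to hypergraphs.
Both papers concern perfect dyadic kernels, and the exponents have to exceed a threshold depending on the hypergraph. The threshold
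comes from the method: repeated Cauchy--Schwarz inequalities and telescoping end with a box norm of each function, and a box norm is controlled only by a
high $L^p$ average. For special forms the fibrewise Calder\'on--Zygmund decomposition of Bernicot \cite{Be} lowers some of the exponents, see
\cite{Ko} and the recent paper \cite{DFR}.

We use the strategy that Li, Martikainen, Ou and Vuorinen \cite{LMOV} developed for bilinear singular integrals, building on \cite{Hy, LM, CPO}.
Starting from the $T1$ conditions, one collapses martingale expansions to products of averages. Random grids collect the error terms into
shifts, the main terms add up to paraproducts, and a sparse bound for these model forms passes to the singular integral. We carry out this
decomposition in each class of variables separately.

The main new ingredient is the estimate for the model forms in Lemma \ref{lem:entropy}, whose construction is designed for $r\ge3$. There we replace the box norm by
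a Legendre transform of it. The transform is still monotone under dyadic subdivision, but it is bounded by an entropy, and so requires only
$L\log L$ integrability. Entropy formulations of subgraph counts are familiar from work on Sidorenko's conjecture, see Szegedy \cite{Sz}, although we need no
result from there.

Let us now describe the setting. Fix $r\ge2$, spaces $X_j=\R^{d_j}$ and disjoint sets $V_j$ of $n_j\ge2$ \emph{vertices}, $j=1,\dots,r$. We call $V_j$ the $j$th
\emph{class}, and the elements of $\calE=V_1\times\dots\times V_r$ \emph{edges}. Every $v\in V_j$ carries a variable $x_v\in X_j$. We write $\bx=(x_v)_v$, and
$x_e=(x_{e_1},\dots,x_{e_r})\in\R^d$ for $e\in\calE$, where $d=\sum_jd_j$. Put
$$
\rho_j=\max_{v,w\in V_j}|x_v-x_w|,\quad \rho=\max_j\rho_j,\quad N_j=(n_j-1)d_j,\quad N=\sum_jN_j.
$$
A function $K$ is a \emph{standard kernel} if for some $\alpha\in(0,1]$ and $C_K<\infty$ we have
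$$
|K(\bx)|\le \frac{C_K}{\rho(\bx)^{N}},\qquad |K(\bx)-K(\bx')|\le C_K\frac{|\bx-\bx'|^\alpha}{\rho(\bx)^{N+\alpha}},
$$
the latter whenever $|\bx-\bx'|\le\rho(\bx)/4$. As in \cite{KT, LMOV}, we work with truncations. That is, we always assume that $(1+\rho)^{N+1}K$ is bounded, and none of our
estimates depends on this bound. For a tuple $F=(F_e)_{e\in\calE}$ of bounded, compactly supported functions on $\R^d$ we define
$$
\Lambda(F)=\int K(\bx)\Phi(\bx)\,d\bx,\qquad \Phi(\bx)=\prod_{e\in\calE}F_e(x_e).
$$
Let $T_e(x_e)$ be the integral of $K$ in all the variables $x_v$, $v\notin e$. These functions play the role of $T1$, and we set
$$
\|K\|_{T1}=C_K+\sup_Q\frac{|\Lambda(1_Q,\dots,1_Q)|}{|Q|}+\max_{e\in\calE}\|T_e\|_{\BMO(\R^d)},
$$
where $Q$ runs over the cubes of $\R^d$. This is our main result.

\begin{thm}\label{thm:main}
Let $1\le p_e\le\infty$ satisfy $\sum_{e\in\calE}1/p_e=1$, and let $\calE_0=\{e\colon p_e<\infty\}$. There is a constant $C$, independent of $K$ and $F$, such that
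\begin{equation}\label{eq:main}
|\Lambda(F)|\le C\|K\|_{T1}\prod_{e\in\calE}\|F_e\|_{L^{p_e}}
\end{equation}
if and only if no vertex belongs to all the edges of $\calE_0$. In this case there are also exponents $1<s_e<p_e$, $e\in\calE_0$, such that
\begin{equation}\label{eq:sparse}
|\Lambda(F)|\le C\|K\|_{T1}\prod_{e\notin\calE_0}\|F_e\|_{L^\infty}\,\sup_{\calS}\sum_{Q\in\calS}|Q|\prod_{e\in\calE_0}\ave{|F_e|^{s_e}}_Q^{1/s_e},
\end{equation}
where $\calS$ runs over the sparse collections of cubes.
\end{thm}

The condition holds whenever all the exponents are finite. The testing conditions are necessary, and they are automatic for convolution kernels (Lemma \ref{lem:testing}).
This gives the following corollary.

\begin{cor}\label{cor:cube}
Let $|\partial^\nu\widehat k(\xi)|\le C_\nu|\xi|^{-|\nu|}$ for all $\nu$, and let $1\le p_\omega\le\infty$ satisfy $\sum_\omega1/p_\omega=1$. The form \eqref{eq:cube} is bounded
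by $C\prod_\omega\|F_\omega\|_{L^{p_\omega}}$ for Schwartz functions, with $C$ depending on $k$ only through the constants $C_\nu$, if and only if the set
$\{\omega\colon p_\omega<\infty\}$ is not contained in a facet of the cube $\{0,1\}^r$.
\end{cor}

Letting $F_e$ increase to $1$ for $e\notin\calE_0$ gives bounds for forms on arbitrary $r$-partite hypergraphs $\calE_0$. For these we still test on all of $\calE$,
and we do not claim that this is necessary. Also, our kernels are singular on the diagonal, while \cite{DT, DST} allow more general subspaces, which we do not treat.

The link between $\Lambda$ and the model forms, which are defined in Section \ref{sec:shifts}, is the following theorem.

\begin{thm}\label{thm:dom}
With $\beta=\alpha/r$ we have
$$
|\Lambda(F)|\lesssim\|K\|_{T1}\Big(\sup_\Pi\Pi(F)+\sum_{k=0}^\infty2^{-\beta k/2}\sup_{\bbS^k}\bbS^k(F)\Big),
$$
where the suprema are over all dyadic grids, all paraproducts $\Pi$ and all shifts $\bbS^k$ of complexity $k$.
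\end{thm}

\subsection*{Additional notation}
The constants $C$ and those implicit in $\lesssim$ may depend on $r$, $n_j$, $d_j$, $\alpha$ and on the exponents in use, but never on the complexity $k$.
Distances are measured in the $\ell^\infty$ norm, and $\ave f_A=\fint_Af$ is the average of $f$ over $A$. We use the convention $0/0=0$.
In each class we fix a reference vertex, denoted by $*$.

\section{Basic definitions}
\subsection{Random dyadic grids and martingales}
We use the random grids of Nazarov, Treil and Volberg \cite{NTV}. Generation $l$ of the grid $\calD^j$ on $X_j$ is
$$
\calD^j_l=\Big\{2^{-l}([0,1)^{d_j}+m)+\sum_{s>l}2^{-s}\omega^j_s\colon m\in\Z^{d_j}\Big\},
$$
where the $\omega^j_s\in\{0,1\}^{d_j}$ are independent and uniformly distributed. The generation $\calD^j_c$ determines all the finer ones. Given $\calD^j_c$, the
generation $\calD^j_{c-k}$ is uniformly distributed among its $2^{kd_j}$ possible positions. The products of cubes of generation $l$, one from each $\calD^j$, form
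the generation $\calD_l$ of a grid $\calD$ on $\R^d$.

Let $E^j_l$ be the conditional expectation with respect to $\calD^j_l$, and $\Delta^j_l=E^j_{l+1}-E^j_l$. We write $\bE^j_l$ for $E^j_l$ applied in all the variables $x_v$, $v\in V_j$.
A \emph{box} of generation $l$ is a product of cubes of generation $l$, one for each variable under consideration. It is \emph{diagonal} if the cubes within each class coincide. Put
$$
D^j_l=\sum_{I\in\calD^j_l}|I|^{1-n_j}1_{I^{n_j}}.
$$
To integrate against $D^j_l$ means to integrate in any one variable of class $j$, and to average the others over the cube of generation $l$ containing it. Note that $D^j_{l+k}\le2^{kN_j}D^j_l$.

Besides the maximal inequalities of Doob, we use the following standard facts, where $1<q<\infty$ (see \cite{HNVW}). For any filtration we have Stein's inequality and the dual Doob inequality
$$
\Big\|\Big(\sum_l|E_lg_l|^2\Big)^{1/2}\Big\|_{q}\lesssim\Big\|\Big(\sum_l|g_l|^2\Big)^{1/2}\Big\|_{q},\qquad
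\Big\|\sum_lE_l|g_l|\Big\|_{q}\lesssim\Big\|\sum_l|g_l|\Big\|_{q}.
$$
Products of martingale differences in the $r$ directions form an unconditional decomposition of $L^q$; this follows by iterating the Littlewood--Paley inequality.
Finally, we need a case of Finner's inequality \cite{Fi}. If $0\le g_1,\dots,g_m\le1$ are functions on a product of probability spaces, and each variable occurs in at most $m-1$ of them, then
\begin{equation}\label{eq:finner}
\int\prod_sg_s\le\prod_s\Big(\int g_s\Big)^{1/(m-1)}.
\end{equation}

\subsection{Testing conditions}
For disjoint cubes $I,I'\subset X_j$ of side length $\ell$ and for $0\le\beta<1$ we have
\begin{equation}\label{eq:adjacent}
\int_I\int_{I'}|x-x'|^{-d_j-\beta}\,dx'\,dx\lesssim\ell^{d_j-\beta}.
\end{equation}

\begin{lem}\label{lem:testing}
\begin{enumerate}[(1)]
\item We have $|\ave K_B|\lesssim2^{lN}\|K\|_{T1}$ for every box $B$ of generation $l$.
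\item If $|\Lambda(F)|\le A\prod_e\|F_e\|_{L^{p_e}}$ for some exponents with $\sum_e1/p_e=1$, then $\|K\|_{T1}\lesssim C_K+A$.
\item If $K$ is a function $k$ of the differences $x_v-x_*$ within the classes, then $\|K\|_{T1}\lesssim C_K+\|\widehat k\|_{L^\infty}$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) For a diagonal box this is part of the definition of $\|K\|_{T1}$. Otherwise two variables $x,x'$ of some class $j$ lie in disjoint cubes. Keep these and one variable from every other class fixed. The integral of $\rho^{-N}$
in the remaining variables is $\lesssim|x-x'|^{-d_j}$, and \eqref{eq:adjacent} gives $\int_B|K|\lesssim C_K2^{-ld}$.

(2) Clearly $|\Lambda(1_Q,\dots,1_Q)|\le A|Q|$. Split $T_e=T'+T''$, where in $T'$ all the variables are restricted to the corresponding factors of $5Q$. Testing with $F_{e'}=1_{5Q}$ for $e'\ne e$ gives
$\int_Q|T'|\lesssim A|Q|$. By the H\"older estimate, the oscillation of $T''$ on $Q$ is $\lesssim C_K$.

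(3) The functions $T_e$ are constant. Moreover, $\Lambda(1_Q,\dots,1_Q)=|Q|\int k(t)\chi(t/\ell(Q))\,dt$ for a fixed compactly supported Lipschitz function $\chi$ with $\chi(0)=1$.
Write $\chi$ as a smooth bump plus a Lipschitz function vanishing at the origin. Use $\widehat k$ for the first part and the size estimate for the second.
\end{proof}

\subsection{Sparse collections and trees}
A collection $\calS$ of cubes is \emph{sparse} if its cubes $Q$ have pairwise disjoint subsets of measure at least $|Q|/2$.
A \emph{tree} with top $Q_0\in\calD$ is a finite collection $\calT$ of dyadic subcubes of $Q_0$ which contains, with any $R$, all the dyadic cubes between $R$ and $Q_0$.
Its \emph{leaves} are the cubes outside $\calT$ whose parent is in $\calT$. They partition $Q_0$.

\section{Entangled shifts}\label{sec:shifts}
In this section the grid is fixed. We also fix a direction $i\in\{1,\dots,r\}$. The letter $x$ denotes a variable in $X_i$, on which $E_l$ and $\Delta_l$ act. We write $\bz$ for the variables of all the other classes,
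and $z_e$ for those among them that belong to the edge $e$. The \emph{star} of a vertex $v\in V_i$ is
$$
\Phi_v(x,\bz)=\prod_{e\ni v}F_e(x,z_e),\qquad\text{so that}\qquad\Phi(\bx)=\prod_{v\in V_i}\Phi_v(x_v,\bz).
$$

\subsection{Cancellative shifts and paraproducts}
Choose distinct vertices $u,u'\in V_i$ and integers $t,t',k_v\in\{0,\dots,k\}$, $v\in V_i$. For functions $f=(f_v)_{v\in V_i}$ on $X_i$ consider
\begin{equation}\label{eq:elem}
\int_{X_i}E_{l+k_u}|\Delta_{l+t}f_u|\cdot E_{l+k_{u'}}|\Delta_{l+t'}f_{u'}|\prod_{v\ne u,u'}E_{l+k_v}|f_v|.
\end{equation}
We denote the sum of \eqref{eq:elem} over all such choices by $\fs_{l,k}(f)$. A \emph{shift} $\bbS^k(F)$ of complexity $k$ is obtained by fixing one choice and further integers $k_j\in\{0,\dots,k\}$, $j\ne i$.
We substitute $f_v=\Phi_v(\cdot,\bz)$ in \eqref{eq:elem}, integrate in $\bz$ against $\prod_{j\ne i}D^j_{l+k_j}$, and sum over $l\in\Z$. In each grid there are $O((k+1)^C)$ shifts of complexity $k$.

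A \emph{paraproduct} is a form
$$
\Pi(F)=\sum_{l\in\Z}\iint\gamma_l(x,z_e)\,|\Delta_l\Phi_u|\prod_{v\ne u}E_l|\Phi_v|\prod_{j\ne i}D^j_l\,dx\,d\bz,
$$
where $u\in V_i$, $e\ni u$, and the functions $\gamma_l\ge0$ satisfy
\begin{equation}\label{eq:carleson}
\fint_{Q}\Big(\sum_{l\ge l_0}\gamma_l^2\Big)^{q/2}\le C_q,\qquad Q\in\calD_{l_0},\quad l_0\in\Z,\quad 1<q<\infty.
\end{equation}
Here the $C_q$ are fixed, large enough constants depending only on $q$ and the dimensions. We assign complexity $0$ to paraproducts.

Shifts and paraproducts are called \emph{model forms}. Splitting the $l$th term according to the cubes $R\in\calD_l$, we write a model form as $\sum_{R\in\calD}|R|\sigma_R(F)$.
The number $\sigma_R(F)$ depends only on the restrictions of the $F_e$ to $R$, and it is a seminorm in each $F_e$.

Shifts control second order errors. If $l\le b\le l+k$, then
\begin{equation}\label{eq:taylor}
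\int\Big|\prod_vE_bf_v-\prod_vE_lf_v-\sum_v(E_b-E_l)f_v\prod_{w\ne v}E_lf_w\Big|\lesssim\fs_{l,k}(f).
\end{equation}
Indeed, telescoping twice writes the expression as a sum of products in which two factors have the form $(E_b-E_l)f_v$ and the others are $E_bf_v$ or $E_lf_v$.
Then use $E_b-E_l=\sum_{l\le c<b}\Delta_c$ and $|\Delta_cf|=E_{c+1}|\Delta_cf|$.

\subsection{An entropy estimate}
Let $Q_0\in\calD_0$, so that $|Q_0|=1$. All norms in this subsection are taken on $Q_0$. Fix $u\in V_i$, an edge $o\ni u$, integers $\tau_j$ for $j\ne i$, and functions $0\le F_e\le1$ for the edges $e\ni u$, $e\ne o$. Put
$$
f_{\bz}(x)=\prod_{e\ni u,\ e\ne o}F_e(x,z_e).
$$
For a function $G$ on $Q_0$ define
$$
s_lG(x,y)=\Big(\fint\big|\Delta_l[G(\cdot,y)f_{\bz}](x)\big|^2\,d\bz\Big)^{1/2},\qquad SG=\Big(\sum_l(s_lG)^2\Big)^{1/2}.
$$
Here $z_o=y$, and the other variables of class $j$ are averaged over the cube of generation $l+\tau_j$ containing the $j$th component of $y$.
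The index $l$ is restricted by $l\ge0$ and $l+\tau_j\ge0$. The estimates below are uniform in the $\tau_j$.

\begin{lem}\label{lem:entropy}
For $H\ge0$ and $p>1$ we have
\begin{equation}\label{eq:entropy}
\sum_l\int_{Q_0}\frac{(s_lH)^2}{E_lH}\lesssim\|H\|_p.
\end{equation}
\end{lem}
\begin{proof}
It suffices to consider finitely many $l$. By approximation and Fatou's lemma we may assume that $H>0$, and that $H$ and the $F_e$ are \emph{step functions}, meaning constant on the cubes of a fixed, very fine generation.
By homogeneity, let $\|H\|_p=1$.

Subdivide $Q_0$ in finitely many steps. Each step replaces the factor in one direction of every current rectangle by its children. Order the steps so that direction $i$ passes from generation $l$ to $l+1$ while
the other directions have the generations $l+\tau_j$. Write a current rectangle as $R=I\times\prod_{j\ne i}J^j$, and let $\Var$ denote the variance over the children $I'$ of $I$. The left side of \eqref{eq:entropy} is at most
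the sum of $|R|\calI_R$ over the rectangles that are split in direction $i$, where
$$
\calI_R=\fint\frac{\Var\ave{H(\cdot,z_o)f_{\bz}}_{I'}}{\ave{H(\cdot,z_o)}_I}\,d\bz
$$
and all the variables of class $j$ are averaged over $J^j$.

\emph{A random configuration.} We attach to $R$ a random configuration $\zeta$. In each class $j\ne i$ it consists of two \emph{principal} points and an ordered list of $m_j$ \emph{auxiliary} points, where $m_j=m$ with
probability $2^{-m-1}$, $m\ge0$. Every point has a position in $J^j$, a role in $V_j$ and a set of labels, which are positive integers. All the following choices are independent.
\begin{itemize}
\item Positions are uniformly distributed.
\item A principal point has the role $o_j$, and carries each label with probability $1/2$.
\item An auxiliary point has a uniformly distributed role in $V_j\setminus\{o_j\}$. It carries exactly one label, which is $\nu$ with probability $\lambda_\nu=1/(\nu(\nu+1))$.
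\end{itemize}
A \emph{transversal} is a choice of one point from each class $j\ne i$. It has a position $z$, and its roles together with $u$ form an edge $e$. Call it \emph{active} if it contains an auxiliary point and all its points have a
label in common. Let $f_\zeta(x)$ be the product of $F_e(x,z)$ over the active transversals. For a positive step function $h$, let $h_\zeta(x)$ be the product of $h(x,z)$ over the $2^{r-1}$ transversals consisting of principal points. Define
$$
m_I(\zeta)=\ave{f_\zeta h_\zeta}_I,\qquad Z_R(h)=\E\,m_I(\zeta)^2.
$$
With probability $2^{1-r}$ there are no auxiliary points, and then $f_\zeta=1$. Thus $r$ applications of the Cauchy--Schwarz inequality give
\begin{equation}\label{eq:Zlower}
Z_R(h)\ge2^{1-r}\E\ave{h_\zeta}_I^2\ge2^{1-r}\ave h_R^{2^r}.
\end{equation}

Suppose that $R$ is split into rectangles $R'$ in some direction $j$. We claim that the average of $Z_{R'}(h)$ is at least $Z_R(h)$. If $j=i$, the difference is exactly $\E\Var m_{I'}(\zeta)$.
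If $j\ne i$, write $m_I(\zeta)^2$ as an average over $x,x'\in I$, and condition on $x,x'$ and on the points of the classes other than $j$. The integrand is then a product with one factor for each point of class $j$, and
the factors of the auxiliary points lie in $[0,1]$. Its expectation is
$$
P^2\sum_{m\ge0}2^{-m-1}\Gamma^m=\frac{P^2}{2-\Gamma},
$$
where $P$ and $\Gamma\in[0,1]$ are averages over $J^j$ of two fixed functions. The claim follows since $P^2/(2-\Gamma)$ is a convex function of $(P,\Gamma)$.

\emph{The potential.} Define
$$
B_R=\max_h\big[2^r\ave{H\log h}_R-Z_R(h)\big],
$$
where $h$ runs over the positive step functions on $R$. This is a finite-dimensional problem, and the maximum is attained because of \eqref{eq:Zlower} and $H>0$. Taking $h=1$ shows that $B_R\ge-1$.
The inequality $H\log h\le H\log H+h$ and \eqref{eq:Zlower} show that
$$
B_{Q_0}\le2^r\ave{H\log H}_{Q_0}+C\lesssim1.
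$$
When $R$ is split, let $h$ be the function that agrees on each $R'$ with a maximiser for $R'$. Using this $h$ as a competitor on $R$, we get
\begin{equation}\label{eq:drop}
B_R-\operatorname{avg}B_{R'}\ge\operatorname{avg}Z_{R'}(h)-Z_R(h)\ge0.
\end{equation}
By telescoping, the left sides of \eqref{eq:drop}, multiplied by $|R|$, have a sum $\lesssim1$. It remains to prove, for a splitting in direction $i$ and for this $h$, that
\begin{equation}\label{eq:gain}
\calI_R\lesssim\E\Var m_{I'}(\zeta).
\end{equation}

\emph{The equation for the maximiser.} Let $y$ be the position of the transversal formed by the first principal points. Perturb $h$ to $he^{t\phi}$ on $R'$ and differentiate at $t=0$. Since the two principal points of a class are
exchangeable, we obtain for every step function $g$ of $x$ that
\begin{equation}\label{eq:EL}
\ave{H(\cdot,y)g}_{I'}=\E\big[\ave{gf_\zeta h_\zeta}_{I'}\,m_{I'}(\zeta)\,\big|\,y\big].
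\end{equation}
Take $g=1$ and keep only the configurations without auxiliary points. This gives
\begin{equation}\label{eq:mass}
\E\big[\ave{h_\zeta}_{I'}^2\,\big|\,y\big]\le2^{r-1}\ave{H(\cdot,y)}_{I'}\lesssim\ave{H(\cdot,y)}_I.
\end{equation}

\emph{Absorbing the star.} Let $\bz$ satisfy $z_o=y$, and let $\nu=\nu(\zeta)$ be the least label carried by no auxiliary point. Form a new configuration $\zeta^+$ as follows. In each class $j\ne i$ append, in a fixed order,
one auxiliary point with role $v$, position $z_v$ and label $\nu$ for every $v\in V_j\setminus\{o_j\}$. Give the label $\nu$ to the first principal point and remove it from the second.
The old transversals keep their status, and the new active ones correspond exactly to the edges $e\ni u$, $e\ne o$. Therefore
$$
f_{\zeta^+}=f_\zeta f_{\bz},\qquad h_{\zeta^+}=h_\zeta.
$$
Let $n=\sum_{j\ne i}(n_j-1)$ be the number of the new points. We can recover $\zeta$ from $\zeta^+$, except for the $2(r-1)$ overwritten choices concerning the label $\nu$. The longer lists, the prescribed roles and labels, and these
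choices change the probability by a constant multiple of $\lambda_\nu^n$. Hence, averaging also over the new positions, we have for all $\Theta\ge0$ that
\begin{equation}\label{eq:law}
\E\fint\lambda_{\nu(\zeta)}^n\Theta(\zeta^+)\,d\bz\lesssim\E\,\Theta(\zeta).
\end{equation}
Moreover, $\nu(\zeta)\le1+\sum_jm_j$, so that $\E\lambda_{\nu(\zeta)}^{-n}\lesssim1$, and $\nu(\zeta)$ is independent of the positions.

For two children $I',I''$ of $I$ put $\delta(\zeta)=m_{I'}(\zeta)-m_{I''}(\zeta)$. By \eqref{eq:EL} with $g=f_{\bz}$,
$$
\ave{H(\cdot,y)f_{\bz}}_{I'}-\ave{H(\cdot,y)f_{\bz}}_{I''}=\E\big[\delta(\zeta^+)m_{I'}(\zeta)+m_{I''}(\zeta^+)\delta(\zeta)\,\big|\,y\big].
$$
We have $m_{I'}(\zeta)\le\ave{h_\zeta}_{I'}$ and $m_{I''}(\zeta^+)\le\ave{h_\zeta}_{I''}$. By the Cauchy--Schwarz inequality and \eqref{eq:mass}, the square of this difference is
$$
\lesssim\ave{H(\cdot,y)}_I\,\E\big[\lambda_{\nu(\zeta)}^n\delta(\zeta^+)^2+\delta(\zeta)^2\,\big|\,y\big].
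$$
Divide by $\ave{H(\cdot,y)}_I$, average over $\bz$, $I'$ and $I''$, and apply \eqref{eq:law}. This proves \eqref{eq:gain}.
\end{proof}

Let $MH=\sup_{l\ge0}E_l|H|$ be the maximal function in the variable $x$.

\begin{cor}\label{cor:square}
Let $1<p<\infty$. If $H\ge0$, then $\|SH\|_{2p/(p+1)}\lesssim\|H\|_p$. If $0\le G\le1$, then $\|SG\|_{2p'}\lesssim1$.
\end{cor}
\begin{proof}
The first claim follows from $(SH)^2\le MH\sum_l(s_lH)^2/E_lH$, H\"older's inequality and \eqref{eq:entropy}.

For the second, let $g\ge0$ and $\|g\|_p=1$. As $s_lG$ is constant in $x$ on the cubes of generation $l+1$, we have
$\int g(SG)^2\lesssim\sum_l\int E_lg\,(s_lG)^2$. Put $\Omega_{-1}=Q_0$, and $\Omega_m=\{Mg>2^m\}$ for $m\ge0$.
At each point there is an $m\ge-1$ such that $E_lg\le2^{m+1}$ and $E_l1_{\Omega_m}=1$, and then $s_lG=s_l(G1_{\Omega_m})$ at this point. Apply \eqref{eq:entropy} to $G1_{\Omega_m}\le1$ with an exponent $1<\tilde p<p$. We get
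$$
\int g(SG)^2\lesssim\sum_{m\ge-1}2^m|\Omega_m|^{1/\tilde p}\lesssim\sum_{m\ge-1}2^{m(1-p/\tilde p)}\lesssim1.\qedhere
$$
\end{proof}

\subsection{One large function}
\begin{prop}\label{prop:large}
Let $o\in\calE$, $F_o\ge0$, and $0\le F_e\le1$ for $e\ne o$. For every model form, every $Q_0\in\calD$ and $1<p<\infty$ we have
$$
\sum_{R\subset Q_0}|R|\sigma_R(F)\lesssim|Q_0|\ave{F_o^p}_{Q_0}^{1/p},
$$
uniformly in the complexity.
\end{prop}
\begin{proof}
Dilate so that $Q_0\in\calD_0$, and consider first a shift. For $v\in V_i$ let $o(v)$ be the edge obtained from $o$ by replacing $o_i$ with $v$. We integrate in $y=z_o$ and average in the other variables of $\bz$.
The product of the factors with $v\ne u,u'$ is at most $g$, where $g=MF_o$ if $o_i\notin\{u,u'\}$, and $g=1$ otherwise. By the inequalities of Cauchy--Schwarz and Minkowski in the averaged variables, our sum is at most
$$
\sum_{l\ge0}\int_{Q_0}g\cdot E_{l+k_u}\big(s_{l+t}F_{o(u)}\big)\cdot E_{l+k_{u'}}\big(s'_{l+t'}F_{o(u')}\big).
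$$
Here $s$ is built from the star of $u$ and the edge $o(u)$ with $\tau_j=k_j-t$, and $s'$ similarly from $u'$. Apply the Cauchy--Schwarz inequality in $l$, then H\"older's and Stein's inequalities, and finally Corollary \ref{cor:square}.
If $o_i\notin\{u,u'\}$, use the exponents $p,2p',2p'$. Otherwise use the exponent $2p/(p+1)>1$ for the square function of $F_o$, and its conjugate for the other square function.

For a paraproduct the argument is the same, with the last factor replaced by $\tilde\gamma_l=(\fint\gamma_l(x,z_e)^2\,d\bz)^{1/2}$. The function $\tilde\gamma_l^2$ is obtained from $\gamma_l^2$ by applying
$E^j_l$ in those directions $j\ne i$ for which $e_j\ne o_j$. Thus \eqref{eq:carleson} and the dual Doob inequality give
\begin{equation}\label{eq:gammatilde}
\Big\|\sum_{l\ge0}\tilde\gamma_l^2\Big\|_q\lesssim1,\qquad 1<q<\infty.\qedhere
\end{equation}
\end{proof}

\subsection{Several small functions}
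If all the functions are at most $1$ and one of them has density $\delta$, Proposition \ref{prop:large} gives the bound $\delta^{1-\vare}$. For a sparse bound we need a power larger than $1$. This is where the
condition of Theorem \ref{thm:main} enters.

\begin{prop}\label{prop:small}
Suppose that $\calE_0\subset\calE$ is non-empty and that no vertex belongs to all of its edges. There is $\kappa>0$ with the following property. Let $\calT$ be a tree with top $Q_0$, let $0\le F_e\le1$ for all $e$, and let
$\ave{F_e}_R\le\delta$ for $e\in\calE_0$ and $R\in\calT$. Then every model form of complexity $k$ satisfies
$$
\sum_{R\in\calT}|R|\sigma_R(F)\lesssim2^{Ck}\delta^{1+\kappa}|Q_0|.
$$
\end{prop}
\begin{proof}
We call the edges of $\calE_0$ \emph{small}. Say that the data are \emph{symmetric} in class $j$ if $n_j=2$ and neither $F_e$ nor the smallness of $e$ depends on $e_j$. We prove the estimate for data that are symmetric in a
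set $\calJ$ of classes and for model forms in directions $i\notin\calJ$, by downward induction on $\calJ$. There is nothing to prove if $\calJ$ contains all the classes, and $\calJ=\emptyset$ is the proposition.
We may assume that $\delta\le1$ and $Q_0\in\calD_0$. The numbers $\vare>0$ and $\lambda=\delta^\theta$, $\theta>0$, are chosen at the end.

For $R\in\calT\cap\calD_l$ with $i$th factor $I$, define the following functions of $\bz$:
$$
q=\ave{|\Delta_{l+t}\Phi_u|^2}_I^{1/2},\qquad m_v=\ave{\Phi_v}_I,\qquad\eta_e=\ave{F_e(\cdot,z_e)}_I.
$$
For a shift, $q'$ is defined like $q$, using $u'$ and $t'$. For a paraproduct, $t=0$ and $q'=\ave{\gamma_l^2}_I^{1/2}$. Let $m$ be the product of the $m_v$ over $v\ne u,u'$, respectively over $v\ne u$. Then
$$
\sigma_R(F)\le2^{Ck}\fint qq'm\,d\bz,
$$
where each variable of $\bz$ is averaged over the corresponding factor of $R$. Write $|||g|||^2=\sum_{R\in\calT}|R|\fint g^2\,d\bz$. For a small edge $e$ we have
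\begin{equation}\label{eq:weights}
|||q\eta_e^{-1/2}|||^2\lesssim2^{Ck}\delta^{1-\vare}\ \text{ if }u\in e,\qquad|||q\eta_e^{1/2}|||^2\lesssim\delta^{1-\vare}\ \text{ if }u\notin e.
\end{equation}
The first bound is Lemma \ref{lem:entropy} with $H=F_e$, because $E_{l+t}F_e\le2^{td}E_lF_e$. The second follows from $\eta_e\le MF_e$, H\"older's inequality and Corollary \ref{cor:square}.
The same bounds hold for $q'$ and $u'$. For a paraproduct only the second one is relevant for $q'$, and it follows from \eqref{eq:gammatilde}.

\emph{Some fibre average is small.} Let $e$ be small, and choose another small edge $e'$ with $e'_i\ne e_i$. Assign one of $e,e'$ to $q$ and the other to $q'$, in such a way that an edge through $u$ is assigned to $q$ and an edge through $u'$ to $q'$.
An edge $e''$ through any other vertex $v\in V_i$ gives $m_v\le\eta_{e''}$. Hence
$$
qq'm\le(\eta_e\eta_{e'})^{1/2}\,\hat q\,\hat q',
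$$
where $\hat q$ and $\hat q'$ are weighted as in \eqref{eq:weights}. So the pairs $(R,\bz)$ for which $\eta_e\le\lambda$ for some small $e$ contribute $\lesssim2^{Ck}\lambda^{1/2}\delta^{1-\vare}$.

\emph{Removing exceptional cubes.} For small $e$ put $\Omega_e=\{MF_e>\lambda\}$, so that $|\Omega_e|\le\delta/\lambda$, and let $\delta'=\delta/\lambda^2$. The maximal cubes $P\in\calT$ with
$\ave{1_{\Omega_e}}_P>\delta'$ for some small $e$ have total measure $\lesssim\lambda$. By Proposition \ref{prop:large}, their subcubes contribute $\lesssim\lambda\delta^{1-\vare}$ to the original sum. The remaining cubes form a tree $\calT'$.

\emph{All fibre averages are large.} If $\eta_e>\lambda$ for all small $e$, then $q$ does not change when $\Phi_u$ is replaced by
$$
\Phi'_u(x,\bz)=\Phi_u(x,\bz)\prod_{e\in\calE_0}1_{\Omega_e}(x,z_e).
$$
Some small edge avoids $u$, so \eqref{eq:weights} gives $|||q'm|||^2\lesssim2^{Ck}\delta^{1-\vare}$. We claim that for some $\kappa'>0$, independent of $\theta$ and $\vare$,
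\begin{equation}\label{eq:star}
\sum_{R\in\calT'}|R|\fint\ave{|\Delta_{l+t}\Phi'_u|^2}_I\,d\bz\lesssim2^{Ct}(\delta')^{1+\kappa'}.
\end{equation}
Given this, the whole sum is
$$
\lesssim2^{Ck}\big(\delta^{1-\vare+\theta/2}+\delta^{(1-\vare)/2+(1-2\theta)(1+\kappa')/2}\big).
$$
Both exponents exceed $1$ if we choose first $\theta$ and then $\vare$ small enough.

It remains to prove \eqref{eq:star}. Split all the cubes of $\calT'$ exactly $t$ times in direction $i$, and dilate $X_i$ by $2^t$. This produces trees with disjoint tops, on which the densities of the sets $\Omega_e$ are at most $2^{td}\delta'$.
We may therefore assume that $t=0$.

Define new data $F'$ by replacing $V_i$ with two vertices, both having the star $\Phi'_u$. The factor $1_{\Omega_e}$ is included in the functions on the two edges that agree with $e$ outside class $i$, and these edges are declared small.
No vertex belongs to all the new small edges, their functions have density at most $\delta'$ on $\calT'$, and the new data are symmetric in the classes $\calJ\cup\{i\}$.

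Let $Y_R$ be the average of $\prod_eF'_e(x_e)$ over the diagonal box determined by $R$. We pass from $R$ to its children one direction at a time, starting with $i$, and consider the increments of $\sum|R|Y_R$.
The increment in direction $i$ is the term of $R$ in \eqref{eq:star}. The increments in the directions $j\in\calJ$ are variances, hence non-negative. In any other direction the increment is an integral of
$\prod_vE_{l+1}f_v-\prod_vE_lf_v$, where the $f_v$ are the stars in that direction. The first order terms in \eqref{eq:taylor} have integral zero, so this increment is bounded by the terms of $R$ in boundedly many shifts of complexity $1$.
The induction hypothesis applies to these shifts. Summing over $\calT'$ and telescoping, we bound the left side of \eqref{eq:star} by
$$
\sum_{P\text{ leaf of }\calT'}|P|Y_P+C(\delta')^{1+\kappa''}
$$
for some $\kappa''>0$. Finally, \eqref{eq:finner} shows that $Y_P\lesssim(\delta')^{n/(n-1)}$, where $n$ is the number of the new small edges.
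\end{proof}

\section{Proof of the dyadic domination, Theorem \ref{thm:dom}}
Let $\|K\|_{T1}=1$, and note that $\beta<1$. Write $\bE_a=\prod_j\bE^j_a$. By Lemma \ref{lem:testing}(1) and the boundedness of $K$, the pairings
$\langle(\bE_A-\bE_{-A})K,\Phi\rangle$ converge boundedly to $\Lambda(F)$ in every grid as $A\to\infty$. We estimate their expectations uniformly in $A$. They are sums over $i=1,\dots,r$ and $-A\le a<A$ of the terms $\langle K_a,\Phi\rangle$, where
$$
K_a=(\bE^i_{a+1}-\bE^i_a)\prod_{j\ne i}\bE^j_{a_j}K,\qquad a_j=\begin{cases}a+1,&j<i,\\a,&j>i.\end{cases}
$$
We fix $i$ from now on. Using the H\"older estimate where $\rho\ge4\cdot2^{-a}$, and Lemma \ref{lem:testing}(1) elsewhere, we get
\begin{equation}\label{eq:Ka}
|K_a|\lesssim\frac{2^{aN}}{(1+2^a\rho)^{N+\alpha}}\le\prod_{j=1}^rW^j_a,\qquad W^j_a:=\frac{2^{aN_j}}{(1+2^a\rho_j)^{N_j+\beta}}.
\end{equation}
The product form of this bound lets us decompose each class separately.

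\subsection*{Step I: one class of variables}
We work in a class $j$ and omit the superscript. The weights have three properties.
\begin{enumerate}
\item[(W1)] The integral of $W_a$ in all the variables but one is $\lesssim1$.
\item[(W2)] If $c\le a$, and $g\ge0$ is constant on the boxes of generation $c+1$ and vanishes on the diagonal ones, then $\int W_ag\lesssim2^{-\beta(a-c)}\int W_cg$.
\item[(W3)] We have $W_c\lesssim\sum_{k\ge0}2^{-\beta k}\,\E[D_{c-k}\mid\calD_c]$.
\end{enumerate}
The first is immediate. For the second use $W_a\le2^{-a\beta}\rho_j^{-N_j-\beta}$. This gives the claim pointwise on the boxes where $\rho_j\gtrsim2^{-c}$. On the other non-diagonal boxes we integrate out all but two variables lying in disjoint cubes, and apply \eqref{eq:adjacent}.
For the third choose $k$ with $2^{k-4}<1+2^c\rho_j\le2^{k-3}$. The cubes of generation $c$ containing the points $x_v$ lie in a cube of side length $2^{k-1-c}$. Given $\calD_c$, they therefore lie in a single cube of generation $c-k$ with probability at least $2^{-d_j}$.

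For a tensor product $\phi=\bigotimes_{v\in V_j}f_v$ define
\begin{align*}
P_c\phi(x)&=\prod_vE_cf_v(x),\qquad L^v_c\phi(x)=\Delta_cf_v(x)\prod_{w\ne v}E_cf_w(x),\\
\calR_c\phi(\bx)&=(\bE_{c+1}-\bE_c)\phi(\bx)-\sum_vL^v_c\phi(x_v).
\end{align*}
These extend to integral operators acting on general functions $\phi$. We have $\int P_c\phi=\int D_c\phi$ and $|L^v_c\phi|\lesssim P_c|\phi|$. The remainder is of second order:
\begin{equation}\label{eq:rem}
\int|\calR_c\phi(x,\dots,x)|\,dx\lesssim\fs_{c,1}(f),\qquad\int D_{c-k}|\calR_c\phi|\lesssim\fs_{c-k,k+1}(f).
\end{equation}
The first estimate is \eqref{eq:taylor}. For the second, telescoping gives
$$
\calR_c\phi(\bx)=\sum_v\Delta_cf_v(x_v)\Big[\prod_{w\ne v}g_w(x_w)-\prod_{w\ne v}E_cf_w(x_v)\Big],
$$
where each $g_w$ is $E_cf_w$ or $E_{c+1}f_w$. Telescope the bracket as well. Each resulting term has a factor $g_w(x_w)-E_cf_w(x_v)$. On the support of $D_{c-k}$ we have $E_{c-k}f_w(x_w)=E_{c-k}f_w(x_v)$, so this factor is bounded by
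$$
\sum_{l=c-k}^{c}\big(|\Delta_lf_w(x_w)|+|\Delta_lf_w(x_v)|\big).
$$
Averaging in the variables other than $x_v$ applies $E_{c-k}$ to the factors that depend on them. What remains is a sum of terms \eqref{eq:elem}.

In class $i$ we write $\bE_{a+1}-\bE_a=A_i+B_i$ with $A_i\phi=\sum_vL^v_a\phi(x_v)$ and $B_i=\calR_a$. In a class $j\ne i$ we write $\bE_{a_j}=A_j+B_j$ with
\begin{align*}
A_j\phi(\bx)&=P_{a_j}\phi(x_*)+\sum_{c<a_j}\sum_v\big[L^v_c\phi(x_v)-L^v_c\phi(x_*)\big],\\
B_j\phi(\bx)&=\sum_{c<a_j}\big[\calR_c\phi(\bx)-\calR_c\phi(x_*,\dots,x_*)\big].
\end{align*}
This identity is the martingale expansion of $\bE_{a_j}\phi(\bx)-\bE_{a_j}\phi(x_*,\dots,x_*)$. The brackets with index $c$ are constant on the boxes of generation $c+1$ and vanish on the diagonal ones, so (W2) applies to them.

For an integral operator $O$, let $|O|$ be the operator whose kernel is the absolute value of that of $O$. For every class $j$, for $O\in\{A_j,A_j+B_j\}$ and $\phi\ge0$, we have
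\begin{equation}\label{eq:tame}
\E\int W_a\,|O|\phi\lesssim\sum_{k\ge0}2^{-\beta k}\,\E\int D_{a-k}\phi.
\end{equation}
For $A_j$ this follows from (W1) and (W2), even without the expectations. For $A_j+B_j$ it follows from $\bE_aW_a+\bE_{a+1}W_a\lesssim W_a$ and (W3). For tensor products we also have
\begin{equation}\label{eq:second}
\E\int W_a|B_j\phi|\lesssim\sum_{k\ge0}(k+1)2^{-\beta k}\,\E\,\fs_{a-k,k+1}(f).
\end{equation}
Indeed, (W2) replaces $W_a$ by $2^{-\beta(a-c)}W_c$ in the term with index $c$. For the part $\calR_c\phi(x_*,\dots,x_*)$ we use (W1) and \eqref{eq:rem}. The part $\calR_c\phi(\bx)$ depends on the grid only through $\calD_c$, so (W3) gives
$$
\E\int W_c|\calR_c\phi|\lesssim\sum_{k\ge0}2^{-\beta k}\,\E\int D_{c-k}|\calR_c\phi|,
$$
and \eqref{eq:rem} applies again.

\subsection*{Step II: second order terms}
The operator $\prod_j(A_j+B_j)$ is the orthogonal projection that defines $K_a$. Hence
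$$
\langle K_a,\Phi\rangle=\Big\langle K_a,\prod_jA_j\Phi\Big\rangle+\sum_j\Big\langle K_a,B_j\prod_{j'<j}A_{j'}\prod_{j'>j}(A_{j'}+B_{j'})\Phi\Big\rangle.
$$
Consider the $j$th term of the last sum. When the other variables are fixed, $\Phi$ is the tensor product of the stars of class $j$. We use \eqref{eq:Ka}, then \eqref{eq:second} in class $j$ and \eqref{eq:tame} in the other classes.
This is legitimate since the grids of different classes are independent. The expected absolute value of the term is
$$
\lesssim\sum_{k_1,\dots,k_r\ge0}(k_j+1)2^{-\beta(k_1+\dots+k_r)}\,\E\int\fs_{a-k_j,k_j+1}\big((\Phi_v)_{v\in V_j}\big)\prod_{j'\ne j}D^{j'}_{a-k_{j'}}\,d\bz.
$$
Put $k=\max_{j'}k_{j'}$ and $l=a-k$. Summing over $a$, we obtain for each $k$ at most $C(k+1)^C$ shifts of complexity $k+1$, with the coefficient $2^{-\beta k}$.

\subsection*{Step III: error terms}
From here on the grid is fixed. Expand $\langle K_a,\prod_jA_j\Phi\rangle$; the series converges absolutely by (W1) and (W2). A term is specified by a set $\calJ\ni i$ of classes, and by vertices $v_j\in V_j$ and generations $c_j$ for $j\in\calJ$,
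where $c_i=a$ and $c_j<a_j$ for $j\ne i$. In the classes $j\notin\calJ$ we take the summand $P_{a_j}$ of $A_j$. Put $O_j=L^{v_j}_{c_j}$ for $j\in\calJ$ and $O_j=P_{a_j}$ for $j\notin\calJ$.

The integral of $K_a$ in the variables outside an edge $e$ is $\Delta^i_a\prod_{j\ne i}E^j_{a_j}T_e$. Since also $L^v_c=\Delta_cL^v_c$, our term equals
\begin{equation}\label{eq:first}
\int_{\R^d}\vartheta\cdot O_1\cdots O_r\Phi,\qquad\vartheta=\prod_{j\in\calJ}\Delta^j_{c_j}\prod_{j\notin\calJ}E^j_{a_j}\,\Theta.
\end{equation}
Here $\Theta$ is a sum of $2^{|\calJ|-1}$ functions $\pm T_e$, and depends only on $\calJ$ and the vertices $v_j$. Let $c=\min_{j\in\calJ}c_j$ and $k=a-c\ge0$. Then
\begin{equation}\label{eq:symbol}
\|\vartheta\|_{L^\infty}\lesssim2^{-\beta k}.
\end{equation}
To see this, write $\vartheta(y)$ as the integral of $K_a$ against a product of one function from each class. For $j\in\calJ\setminus\{i\}$ this function is $\delta(y^j,x_{v_j})-\delta(y^j,x_*)$, where $\delta$ is the kernel of $\Delta^j_{c_j}$.
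By (W2) and (W1) it contributes $2^{-\beta(a-c_j)}$. In the other classes the function is the kernel of $E^j_{a+1}$ in one variable, which contributes $O(1)$ by (W1).

We now move all the averages to the generation $c$. Let $U^v_c\phi=f_v\prod_{w\ne v}E_cf_w$, and define
$$
\tilde O_j=\Delta_{c_j}U^{v_j}_c\quad(j\in\calJ),\qquad\tilde O_j=E_cU^*_c+\sum_v(E_{a_j}-E_c)U^v_c\quad(j\notin\calJ).
$$
For tensor products we have
$$
\int|(O_j-\tilde O_j)\phi|\lesssim\fs_{c,k+1}(f).
$$
For $j\notin\calJ$ this is \eqref{eq:taylor}. For $j\in\calJ$ the difference equals $\Delta_{c_j}f_{v_j}$ times $\prod_{w\ne v_j}E_{c_j}f_w-\prod_{w\ne v_j}E_cf_w$, and we telescope the latter.
Moreover, for $\phi\ge0$ both $\int|O_j|\phi$ and $\int|\tilde O_j|\phi$ are $\lesssim\int D_{c+t}\phi$ for some $0\le t\le k+1$.

Replace $O_j$ by $\tilde O_j$ in \eqref{eq:first}, one class at a time. By \eqref{eq:symbol} the error is $\lesssim2^{-\beta k}$ times terms of generation $c$ in shifts of complexity $k+1$. For given $c$ and $k$ there are at most $C(k+1)^r$ choices of the $c_j$.
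So the errors add up to the same kind of sum as in Step II.

\subsection*{Step IV: paraproducts}
After the replacement, \eqref{eq:first} is a sum of boundedly many terms
$$
\int_{\R^d}\Big(\prod_{j\in\calJ}\Delta^j_{c_j}\prod_{j\notin\calJ}O'_j\,\Theta\Big)\cdot U^{e_1}_c\cdots U^{e_r}_c\Phi,
$$
where $e\in\calE$ and each $O'_j$ is either $E^j_c$ or $E^j_{a_j}-E^j_c$. Fix $\calJ$, $\Theta$, $e$, the types of the $O'_j$, and the least index $j_0\in\calJ$ with $c_{j_0}=c$. There are boundedly many such choices.
For each $c$, sum over $a$ and over the other $c_j$. The result is
$$
\sum_c\int_{\R^d}b_c\cdot U^{e_1}_c\cdots U^{e_r}_c\Phi,\qquad b_c=\sum_{(c_j)}\prod_{j\in\calJ}\Delta^j_{c_j}\prod_{j\notin\calJ}O'_j\,\Theta.
$$
Since $b_c=\Delta^{j_0}_cb_c$, we may move $\Delta^{j_0}_c$ onto the star of $e_{j_0}$. The absolute value of the sum is then at most a paraproduct in direction $j_0$ with $\gamma_c=|b_c|$, provided that \eqref{eq:carleson} holds.

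Let $Q\in\calD_{l_0}$. For $c\ge l_0$ each $O'_j$ is a sum of distinct operators from the list $E^j_{l_0},\Delta^j_{l_0},\Delta^j_{l_0+1},\dots$. The tuple $(c_j)_{j\in\calJ}$ determines both $a=c_i$ and $c=c_{j_0}$.
Consequently, for any signs, $\sum_{c\ge l_0}\pm b_c$ is obtained on $Q$ from $\Theta-\ave\Theta_Q$ by an $r$-parameter martingale transform with coefficients in $\{0,\pm1\}$. By Khintchine's inequality, unconditionality and the John--Nirenberg inequality,
$$
\fint_Q\Big(\sum_{c\ge l_0}|b_c|^2\Big)^{q/2}\lesssim\fint_Q|\Theta-\ave\Theta_Q|^q\lesssim1.
$$
This is \eqref{eq:carleson}.

\subsection*{Synthesis}
Steps II--IV bound the expectation of $|\langle(\bE_A-\bE_{-A})K,\Phi\rangle|$, uniformly in $A$, by a constant times
$$
\sup_\Pi\Pi(F)+\sum_{k\ge0}(k+1)^C2^{-\beta k}\sup_{\bbS^{k+1}}\bbS^{k+1}(F).
$$
Letting $A\to\infty$ proves Theorem \ref{thm:dom}. \qed

\section{Sparse form domination for shifts}
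Let $p_e$ and $\calE_0$ be as in Theorem \ref{thm:main}, and assume that no vertex belongs to all the edges of $\calE_0$. Then $\calE_0$ has at least two elements, so all $p_e>1$.

\begin{prop}\label{prop:sparse}
There are exponents $1<s_e<p_e$, $e\in\calE_0$, such that every model form of complexity $k$ satisfies
$$
\sum_{R\in\calD}|R|\sigma_R(F)\lesssim2^{\beta k/4}\sup_{\calS}\sum_{Q\in\calS}|Q|\prod_{e\in\calE_0}\ave{|F_e|^{s_e}}_Q^{1/s_e}
$$
whenever $|F_e|\le1$ for $e\notin\calE_0$.
\end{prop}
\begin{proof}
We may assume that all $F_e\ge0$. Let $\calT$ be a tree with top $Q_0$. Suppose first that all $F_e\le1$, and that $\ave{F_e}_R\le\delta_e\le1$ for $e\in\calE_0$ and $R\in\calT$. Let $\delta_-$ and $\delta_+$ be the smallest and the largest $\delta_e$.
We may take $\kappa\le1$ in Proposition \ref{prop:small}. A geometric mean of Propositions \ref{prop:large} and \ref{prop:small} gives, for $0<\lambda,\vare<1$, that
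$$
\sum_{R\in\calT}|R|\sigma_R(F)\lesssim2^{C\lambda k}\,\delta_-^{(1-\vare)(1-\lambda)}\,\delta_+^{(1+\kappa)\lambda}\,|Q_0|.
$$
Let $\theta=\min_{e\in\calE_0}1/p_e$. Choose $\lambda\le\theta/2$ so small that $C\lambda\le\beta/4$, and that $s_e:=p_e/(1+\eta)>1$ for $\eta=\kappa\lambda/4$. Then choose $\vare$ so that the exponents of $\delta_-$ and $\delta_+$ add up to $1+2\eta$.
The exponent of $\delta_+$ is at most $\theta$, and $\delta_-^{1-\theta}\delta_+^\theta\le\prod_e\delta_e^{1/p_e}$. Therefore
\begin{equation}\label{eq:restricted}
\sum_{R\in\calT}|R|\sigma_R(F)\lesssim2^{\beta k/4}|Q_0|\prod_{e\in\calE_0}\delta_e^{(1+2\eta)/p_e}.
\end{equation}

Next, drop the bound $F_e\le1$ for $e\in\calE_0$, and assume instead that $\ave{F_e^{s_e}}_R\le1$ for $R\in\calT$. Split $F_e=\sum_{m\ge0}F_{e,m}$ according to the sets $\{F_e\le1\}$ and $\{2^{m-1}<F_e\le2^m\}$, $m\ge1$.
The function $2^{-m}F_{e,m}$ is at most $1$, and its averages on $\calT$ are $\lesssim2^{-ms_e}$. By subadditivity and \eqref{eq:restricted},
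\begin{equation}\label{eq:tree}
\sum_{R\in\calT}|R|\sigma_R(F)\lesssim2^{\beta k/4}|Q_0|\prod_{e\in\calE_0}\sum_{m\ge0}2^m2^{-m(1+2\eta)/(1+\eta)}\lesssim2^{\beta k/4}|Q_0|.
\end{equation}

Finally, it suffices to estimate a sum over finitely many cubes $R$. Put the maximal ones into $\calS$. For $Q\in\calS$, add to $\calS$ the maximal dyadic cubes $P\subset Q$ such that
$$
\ave{F_e^{s_e}}_P>2\,\#\calE_0\,\ave{F_e^{s_e}}_Q\qquad\text{for some }e\in\calE_0,
$$
and iterate. These cubes $P$ cover at most half of $Q$, so $\calS$ is sparse. The subcubes of $Q$ that lie in no such $P$, down to the finest generation in our sum, form a tree. On it we apply \eqref{eq:tree} to suitable multiples of the $F_e$.
Summing over $Q\in\calS$ gives the claim.
\end{proof}

Theorem \ref{thm:dom} and Proposition \ref{prop:sparse} give \eqref{eq:sparse}. The sparse sum in \eqref{eq:sparse} is at most
$$
2\int\prod_{e\in\calE_0}\big(M_{\mathrm{HL}}|F_e|^{s_e}\big)^{1/s_e},
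$$
where $M_{\mathrm{HL}}$ is the Hardy--Littlewood maximal operator over cubes. Since $s_e<p_e$, H\"older's inequality gives \eqref{eq:main}.

\section{Sharpness of the range}
The following example is a variant of those of Kova\v c \cite{Ko} for the twisted paraproduct.

\begin{proof}[Completion of the proof of Theorem \ref{thm:main}]
Suppose that all the edges of $\calE_0$ contain a vertex $u$, say $u\in V_1$. Fix $o\in\calE_0$, a vertex $u'\in V_1\setminus\{u\}$, and a vertex $v\in V_2\setminus\{o_2\}$. Take $u,v,o_3,\dots,o_r$ as the reference vertices, and put
$o'=(u',v,o_3,\dots,o_r)$. Then $o'\notin\calE_0$.

For each non-reference vertex $w$ choose a smooth function $\varphi_w$ as follows, where $\mathbf e$ denotes the first coordinate vector. The function $\varphi_{u'}$ is supported in $\{|s-\mathbf e|\le1/10\}$, and the others in $\{|s|\le1\}$.
All have integral $1$, except that $\int\varphi_{o_2}=0$ and $\int\varphi_{o_2}(s)e^{is\cdot\mathbf e}\,ds=1$. Let
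$$
K(\bx)=\sum_{k=1}^L2^{kN}\prod_{j=1}^r\prod_{w\in V_j\setminus\{*\}}\varphi_w\big(2^k(x_w-x_*)\big).
$$
This is a dyadic sum of dilates of a bump with mean zero. By Lemma \ref{lem:testing}(3), $\|K\|_{T1}\lesssim1$ uniformly in $L$.

Write the points of $\R^d$ as $y=(y^1,\dots,y^r)$. Let $\vare=2^{-L}/10$, and let $\sigma_k$ be independent random signs. Put $B=[-3,3]^d$ and $B_\vare=B\cap\{|y^1|\le\vare\}$, and define
\begin{align*}
F_o(y)&=1_{B_\vare}(y)\sum_{k=1}^L\sigma_ke^{i2^ky^2\cdot\mathbf e},\\
F_{o'}(y)&=1_{[-1,1]^d}(y)\sum_{k=1}^L\sigma_ke^{-i2^ky^2\cdot\mathbf e}\,1_{\{|2^ky^1-\mathbf e|\le1/5\}}.
\end{align*}
For the other edges let $F_e=1_{B_\vare}$ if $e\in\calE_0$, and $F_e=1_B$ otherwise. The summands of $F_{o'}$ have disjoint supports, so $|F_{o'}|\le1$. By Khintchine's inequality,
$$
\E\prod_e\|F_e\|_{L^{p_e}}\lesssim\vare^{d_1}L^{1/2}.
$$
On the other hand, if $|x_u|\le\vare$, then the $k$th summand of $K$ sees only the $k$th summand of $F_{o'}$. Taking the expectation selects the $k$th summand of $F_o$. Hence
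$$
\E\,\Lambda(F)=L\,(2\vare)^{d_1}\,2^{d-d_1}.
$$
So \eqref{eq:main} fails for large $L$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:cube}]
Take $d_j=1$ and $V_j$ a copy of $\{0,1\}$. The edges through a given vertex then form a facet of the cube. Cut $\widehat k$ off smoothly to $2^{-L}\le|\xi|\le2^L$. The resulting kernels are Schwartz functions which satisfy the standard estimates uniformly in $L$,
see \cite[Chapter VI]{Ste}. Lemma \ref{lem:testing}(3) and Theorem \ref{thm:main} give uniform bounds, which extend to Schwartz functions $F_\omega$ by dominated convergence. For such functions the forms converge to \eqref{eq:cube} as $L\to\infty$.
Conversely, the kernels of the above example satisfy the hypothesis of the corollary uniformly in $L$, and the functions $F_e$ can be mollified.
\end{proof}

\end{document}
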